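\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amscd,amsmath,amssymb}
\usepackage[a4paper,text={140mm,240mm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\one}{{\mathbf 1}}
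\newcommand{\dR}{{\rm dR}}
\newcommand{\cdh}{{\rm cdh}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\HN}{{\rm HN}}
\newcommand{\id}{{\rm id}}
\newcommand{\pr}{{\rm pr}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Cycle classes along degenerations]{Deformation of cycle classes along degenerations and the standard conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the formal deformation theorem of Bloch, Esnault and Kerz from smooth families to regular projective schemes over $k[[t]]$ with arbitrarily singular special fiber. We also show that its K\"unneth hypothesis is close to necessary. If it could be dropped, even to first order, then the Lefschetz standard conjecture would hold for every complex variety whose cohomology ring does not carry a very special pair of odd derivations.
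\end{abstract}

\maketitle

\section{Introduction}

\noindent
For a smooth projective variety $Z$ of dimension $d$ over a field $K$ of characteristic $0$, the K\"unneth standard conjecture in degree $i$ is the following statement.

\medskip

${\bf (C)}^i_Z$: The projection of $H^*_\dR(Z/K)$ onto $H^i_\dR(Z/K)$ is induced by an element of $\CH^d(Z\times_KZ)_\Q$.

\medskip

\noindent
This is the Chow--K\"unneth property of \cite{BEK} without the requirement of idempotence. It holds for abelian varieties, complete intersections, and products of curves and surfaces, see \cite{Kl1}.

Fix a field $k$ of characteristic $0$ and put $S=\Spec k[[t]]$, $K=k((t))$. Let $X$ be a connected regular scheme, flat and projective over $S$. Write $X_\eta$ for its generic fiber and $X_n$ for its reduction modulo $t^n$. The scheme $X_1$ may be singular, reducible and non-reduced. Its algebraic de Rham cohomology has a specialization map
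\[
\spe: H^*_\dR(X_1/k)\to H^*_\dR(X_\eta/K),
\]
recalled in Section~\ref{sec.cyc}. If $X/S$ is smooth, $\spe$ is injective and sends a class to its horizontal lift. Our main result is:

\begin{thm}\label{main}
Let $X/S$ be as above and assume ${\bf (C)}^i_{X_\eta}$ for all even $i$. For $\xi_1\in K_0(X_1)_\Q$ the following are equivalent:
\begin{itemize}
\item[(i)] $\spe\ch(\xi_1)\in\bigoplus_pF^pH^{2p}_\dR(X_\eta/K)$,
\item[(ii)] some $\hat\xi\in(\varprojlim_nK_0(X_n))\otimes\Q$ satisfies
\[
\spe\ch(\hat\xi|_{X_1})=\spe\ch(\xi_1).
\]
\end{itemize}
\end{thm}

For smooth $X/S$ this gives the main theorem of Bloch, Esnault and Kerz \cite[Thm.~1.2]{BEK}. The theorem applies unconditionally to every regular projective model of an abelian variety or of a complete intersection. The idea of correcting $\xi_1$ by a K\"unneth projector comes from \cite{BEK}. Their calculus of correspondences on $X_n$ needs smoothness. We replace it by the decomposition theorem on a model of finite type over $\Q$, see Section~\ref{sec.deg}.

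\begin{rmk}
For $k$ algebraic over $\Q$ and $X/S$ smooth no K\"unneth hypothesis is needed, see \cite{GG}, \cite{BEK}, \cite{Mo}. Over the same fields, Binda, Lundemo, Merici and Park \cite{BLMP} give a lifting criterion for semistable $X/S$ in terms of logarithmic de Rham cohomology. For general $k$ there are further obstructions, coming from $\Omega^1_{k/\Q}$.
\end{rmk}

One would like to have Theorem~\ref{main} without any K\"unneth hypothesis. For smooth $X/S$ this is predicted by Grothendieck's variational Hodge conjecture \cite[App.~A]{BEK}. We do not prove it. Instead we show how much already follows from a very weak form of it.

\medskip

${\bf (D)}$: Whenever $X/\CC[[t]]$ is smooth projective and $\xi_1\in K_0(X_1)_\Q$ satisfies (i), there is $\xi_2\in K_0(X_2)_\Q$ with $\ch(\xi_2|_{X_1})=\ch(\xi_1)$.

\medskip

Let $Y$ be a connected smooth projective complex variety of dimension $n$ with an ample class $L$. Let $A^p(Y)\subset H^{2p}(Y)=H^{2p}(Y,\Q)$ be the space of algebraic classes, and $\bar A^p(Y)$ its quotient by numerical equivalence. The Lefschetz standard conjecture ${\bf (B)}_Y$ says that the operator $\Lambda$ which completes $L$ and the grading to an $\mathfrak{sl}_2$-triple is algebraic. It implies ${\bf (C)}^i_Y$ for all $i$ \cite{Kl1}.

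Call $Y$ \emph{exceptional} if there is a Hodge substructure of rank two
\[
U\subset\bigoplus_j\Hom(H^j(Y),H^{j+1}(Y))
\]
whose elements are graded derivations of square zero that annihilate all algebraic classes on all powers of $Y$. Such derivations commute with algebraic correspondences, so a variety satisfying ${\bf (B)}_Y$ is not exceptional.

\begin{thm}\label{conv}
Assume ${\bf (D)}$. Then the following hold for all $(Y,L)$.
\begin{itemize}
\item[(a)] $A^{n-w}(Y)=L^{n-2w-1}A^{w+1}(Y)$ whenever $2w<n$.
\item[(b)] For $2p\le n$ the map $L^{n-2p}:\bar A^p(Y)\to\bar A^{n-p}(Y)$ is bijective, and the form $(-1)^p\langle a,L^{n-2p}a\rangle$ is positive definite on the kernel of $L^{n-2p+1}$ in $\bar A^p(Y)$.
\item[(c)] ${\bf (B)}_Y$ holds if and only if $Y$ is not exceptional.
\end{itemize}
\end{thm}

For example, ${\bf (D)}$ gives ${\bf (B)}_Y$ if $Y$ has no odd cohomology, or if no $\Hom(H^j(Y),H^{j+1}(Y))$ contains a Hodge structure of rank two. Thus the conclusion of Theorem~\ref{main} for all smooth families would give back its hypothesis for all non-exceptional complex varieties. We are not able to rule out exceptional varieties, so we stop short of an equivalence between ${\bf (D)}$ and the standard conjectures.

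Parts (a), (b) and (c) are proved in Sections~\ref{sec.hyp}, \ref{sec.num} and \ref{sec.sup}. The last two use only (a).

\section{De Rham cohomology and cyclic homology}\label{sec.cyc}

\noindent
For a quasi-projective $k$-scheme $V$, we write $H^*_\dR(V/k)$ for Hartshorne's algebraic de Rham cohomology \cite{Ha}. It depends only on $V_{\rm red}$, receives a Chern character, and maps naturally to $H^*(V,\Omega^\bullet_{V/k})$.

Let $B$ be a noetherian $k[t]$-algebra with $B/t$ of finite type over $k$, and let $\hat B$ be its $t$-adic completion. Let $\sX$ be a projective $B$-scheme with reductions $\sX_n$ modulo $t^n$. The theorem on formal functions gives
\begin{equation}\label{ff}
\varprojlim_nH^*(\sX_n,\Omega^{\ge p}_{\sX_n/B})=H^*(\sX,\Omega^{\ge p}_{\sX/B})\otimes_B\hat B .
\end{equation}
So the maps $H^*_\dR(\sX_1/k)=H^*_\dR(\sX_n/k)\to H^*(\sX_n,\Omega^\bullet_{\sX_n/B})$ define
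\[
\spe:H^*_\dR(\sX_1/k)\to H^*(\sX,\Omega^\bullet_{\sX/B})\otimes_B\hat B[1/t].
\]
This is functorial in $(k,B,\sX)$. For $B=k[[t]]$ it is the map of the introduction.

\begin{proof}[Proof of Theorem~\ref{main}, {\rm (ii)} $\Rightarrow$ {\rm (i)}]
The classes $\ch_p(\hat\xi|_{X_n})$ form an element of the left side of \eqref{ff}. Its image in $H^{2p}_\dR(X_\eta/K)$ lies in $F^p$ and equals $\spe\ch_p(\hat\xi|_{X_1})$.
\end{proof}

For the converse we use negative cyclic homology, as Morrow does in the smooth case \cite{Mo}.

\begin{prop}\label{lift}
Let $\sX$ be smooth and quasi-projective over a number field $E\subset\CC$, and let $\sX_1\subset\sX_2\subset\cdots$ be closed subschemes with the same support. Suppose that the Betti Chern character of $\xi\in K_0(\sX_1)_\Q$ extends to $H^*(\sX(\CC),\Q)$. Then there is $\hat\xi\in(\varprojlim_nK_0(\sX_n))\otimes\Q$ with $\ch(\hat\xi|_{\sX_1})=\ch(\xi)$ in $H^*_\dR(\sX_1/E)$.
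\end{prop}

\begin{proof}
Let $\HN$ be negative cyclic homology over $\Q$, and $\HN_\cdh$ its cdh-sheafification. By \cite[Thms.~1.6 and 2.2]{CHW}, for $V$ of finite type over $E$ there is a natural homotopy cartesian square
\begin{equation}\label{square}
\begin{CD}
K(V)@>>>\HN(V)\\
@VVV@VVV\\
KH(V)@>>>\HN_\cdh(V),
\end{CD}
\end{equation}
and $\pi_0\HN_\cdh(V)=\bigoplus_pH^{2p}_\cdh(V,\Omega^{\ge p})$. Forms over $\Q$ and over $E$ agree. The vertical maps are equivalences for smooth $V$, and the lower row depends only on $V_{\rm red}$.

By \cite{De1}, $F^pH^{2p}_\dR(V/E)$ is the cohomology of $\Omega^{\ge p}(\log)$ on a compactified smooth hypercovering of $V$. Forgetting the boundary gives a natural map
\[
\iota:\bigoplus_pF^pH^{2p}_\dR(V/E)\to\pi_0\HN_\cdh(V).
\]
It is injective, because its composite with the map to $H^*_\cdh(V,\Omega^\bullet)=H^*_\dR(V/E)$ is the inclusion. The map $K_0(V)\to\pi_0\HN_\cdh(V)$ is $\iota\circ\ch$. For smooth projective $V$ this is in \cite{We}. The quasi-projective case follows, as every class is pulled back from a product of Grassmannians.

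We may assume that $\xi$ is integral. Restriction is strict for the Hodge filtration, so $\ch(\xi)$ extends to some $\alpha\in\bigoplus_pF^pH^{2p}_\dR(\sX/E)$. The pair $(\xi,\iota\alpha)$ therefore comes from $\pi_0$ of the homotopy fiber product
\[
KH(\sX_1)\times_{\HN_\cdh(\sX_1)}\HN(\sX).
\]
By \eqref{square} this spectrum maps compatibly to all $K(\sX_n)$. We obtain $\hat\xi$ with $\iota\ch(\hat\xi|_{\sX_1})=\iota\ch(\xi)$.
\end{proof}

\section{Deformation along a degeneration}\label{sec.deg}

\noindent
Let $X$ and $\xi_1$ be as in Theorem~\ref{main} and assume (i). Put $d=\dim X_\eta$.

\begin{lem}\label{model}
There are a smooth $\Q[t]$-subalgebra $B\subset k[[t]]$ and a flat projective morphism $f:\sX\to\sS=\Spec B$ with $X=\sX\times_\sS S$, such that:
\begin{itemize}
\item[(1)] $T=\Spec B/t$ is irreducible and $f$ is smooth over $\sS^\circ=\sS\setminus T$,
\item[(2)] $\sX$ is smooth over $\Q$,
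\item[(3)] $\xi_1$ comes from a class $\xi\in K_0(\sX_1)_\Q$, where $\sX_1=f^{-1}(T)$,
\item[(4)] for each $p$ there is a $\Q$-cycle $\Gamma_p$ of dimension $\dim\sX$ on $\sX\times_\sS\sX$ which induces the projection onto $H^{2p}$ on the fibers over $\sS^\circ$.
\end{itemize}
\end{lem}

\begin{proof}
By N\'eron desingularization \cite[Sec.~4]{Ar}, $k[[t]]$ is the filtered union of its smooth $\Q[t]$-subalgebras $B$. Then $K$ is the union of the rings $B[1/t]$. We may also shrink $\sS$ around the image $s$ of the closed point of $S$. Spreading out, and taking closures of cycles, gives $\sX\subset\PP^N_B$ with (1), (3) and (4).

Let $x\in\sX$ lie over $s$ and let $x'\in X_1$ lie over $x$. As $X$ is regular, the ideal of $\sX$ at $x$ contains $N-d$ elements which are independent in the cotangent space of $\PP^N_S$ at $x'$. They are then independent in the cotangent space of $\PP^N_B$ at $x$. Since $\sX$ has codimension $N-d$, it is regular at $x$. As $f$ is proper, (2) holds after shrinking $\sS$.
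\end{proof}

Fix $p$. Let $\VV$ be the local system $R^{2p}f_*\Q$ on $\sS^\circ(\CC)$, and let $j:\sS^\circ\to\sS$ be the inclusion. Put $M=H^{2p}(\sX,\Omega^\bullet_{\sX/B})$ and $\sH=M[1/t]$.

The Betti class $\ch_p(\xi)$ extends to $f^{-1}(V)$ for an open neighborhood $V$ of $T(\CC)$. We take $V$ so that each of its components meets $T(\CC)$. The extension defines a flat section $\sigma_p$ of $\VV$ on $V^\circ=V\setminus T(\CC)$. It also defines a holomorphic section of $M^{\rm an}$ on $V$ which agrees with $\sigma_p$ on $V^\circ$. By the comparison theorem \cite[Ch.~IV]{Ha}, the formal expansion of this section along $T$ is $\spe\ch_p(\xi)$. In particular
\begin{equation}\label{germ}
\text{the germ }\sigma_p\in H^0(T(\CC),j_*\VV)\text{ determines }\spe\ch_p(\xi).
\end{equation}
This applies to any class in $K_0(\sX_1)_\Q$. The next step uses (i). The appeal to \cite{CDK} follows \cite[App.~A]{BEK}.

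\begin{prop}\label{flat}
There are a number field $E\subset\CC$ and an \'etale morphism $\sS'\to\sS_E$, which is an isomorphism over $T_E$, such that each germ $\sigma_p$ extends to a section of $R^{2p}f_*\Q$ on $(\sS'\setminus T_E)(\CC)$.
\end{prop}

\begin{proof}
Taking fiber products, we may treat one $p$ at a time. Choose generators $\lambda_i$ of the dual of the projective $B[1/t]$-module $\sH/F^p$ which map $M$ into $B$. The elements $a_i=\lambda_i(\spe\ch_p(\xi))\in\hat B$ are expansions of holomorphic functions on $V$. Let $Z\subset V$ be the common zero set of these functions. Then $Z\cap V^\circ$ is the locus where $\sigma_p$ is a Hodge class. By (i), the $a_i$ lie in the kernel of $\hat B\to k[[t]]$.

We claim that $Z=V$. Otherwise some $a_i$ is non-zero. Since $B/t$ is a domain, $\hat B$ injects into the completed local ring of $\sS(\CC)$ at every point of $T(\CC)$. So $Z$ is nowhere dense.

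By \cite[Thm.~1.1]{CDK}, the integral Hodge classes of bounded norm in the fibers of $\VV$ form an algebraic variety, finite over $\sS^\circ_\CC$. Its components of maximal possible dimension $\dim\sS$ are open in the \'etale space of $\VV$. Apply this to an integral multiple of $\sigma_p$. As $Z$ is nowhere dense, the values on $Z\cap V^\circ$ lie on the remaining components. Hence some non-zero $g\in B\otimes\CC$ vanishes on $Z$.

The maximal ideals of the $t$-adic completion $(B\otimes\CC)^\wedge$ are the points of $T(\CC)$. So the analytic Nullstellensatz gives an equation $g^m=\sum b_ia_i$ in $(B\otimes\CC)^\wedge$. A $\Q$-linear form $\CC\to\Q$ induces a $\hat B$-linear map $(B\otimes\CC)^\wedge\to\hat B$, and we can choose it so that $g^m$ has non-zero image. This image lies in $B$ and in the ideal generated by the $a_i$. That contradicts $B\subset k[[t]]$ and proves the claim.

Thus the connected components of the \'etale space of $\VV$ which meet $\sigma_p(V^\circ)$ consist of Hodge classes of bounded norm and bounded denominator. They form a finite covering of $\sS^\circ(\CC)$, which is defined over a number field $E$. Let $\sS''$ be the normalization of $\sS_E$ in this covering. The section $\sigma_p$ identifies $V$ with an open and closed part of its preimage in $\sS''(\CC)$. Enlarge $E$, and remove from $\sS''$ those connected components of the preimage of $T_E$ which lie outside this part. The result is $\sS'$.
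\end{proof}

Put $\sK=Rf_*\Q$ on $\sS(\CC)$. As $\sX$ is smooth, $\End(\sK)$ is the Borel--Moore homology of $(\sX\times_\sS\sX)(\CC)$ in degree $2\dim\sX$. So $\Gamma_p$ acts on $\sK$, and hence on $H^*(\sX_1(\CC),\Q)=H^*(T(\CC),\sK)$.

\begin{lem}\label{corr}
There is an endomorphism $\Pi_p$ of $K_0(\sX_1)_\Q$ with $\ch\circ\,\Pi_p=\Gamma_p\circ\ch$ in Betti cohomology.
\end{lem}

\begin{proof}
We use the Riemann--Roch transformation $\tau$ from relatively perfect complexes to bivariant homology \cite[Part~II, Sec.~1]{FM}. It commutes with products, proper pushforward and Tor-independent pullback. For identity maps it is $\ch$. For maps to a point it factors through the Riemann--Roch isomorphism $G_0(-)_\Q\cong\CH_*(-)_\Q$.

Let $\sP\in G_0(\sX\times_\sS\sX)_\Q$ correspond to $\pr_2^*{\rm td}(\sX)\cap\Gamma_p$. As $\sX$ is smooth, $\sP$ is perfect relative to $\pr_2$, and its bivariant class relative to $\pr_2$ is $\tau(\sP)=\Gamma_p$. As $\pr_2$ is flat, we can pull $\sP$ back along $\sX_1\to\sX$ to a relatively perfect class $\sP_1$ on $\sX_1\times_T\sX_1$. Put $\Pi_p(x)=\pr_{2*}(\pr_1^*x\cdot\sP_1)$. The three compatibilities of $\tau$ give the formula.
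\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, {\rm (i)} $\Rightarrow$ {\rm (ii)}]
The algebra $\End(\sK)$ is finite dimensional. So there is a polynomial $q_p$ with $q_p(0)=0$ and $q_p(1)=1$ for which $e_p=q_p(\Gamma_p)$ is idempotent. Using Adams operations, choose $\xi^{(p)}\in K_0(\sX_1)_\Q$ with $\ch(\xi^{(p)})=\ch_p(\xi)$. Put
\[
\xi'=\sum_pq_p(\Pi_p)\,\xi^{(p)} .
\]
Then $\ch_p(\xi')=e_p\ch_p(\xi)$ by Lemma~\ref{corr}. Since $e_p$ is the identity on $\VV$, the classes $\xi$ and $\xi'$ have the same germs $\sigma_p$. By \eqref{germ} we get $\spe\ch(\xi')=\spe\ch(\xi)$.

Now pass to the \'etale neighborhood $\sS'$ of Proposition~\ref{flat}, keeping the notation for pullbacks. By the decomposition theorem \cite[6.2.5]{BBD}, $\sK$ is a sum of shifted simple perverse sheaves. The same holds for its summand $e_p\sK$, which restricts to $\VV[-2p]$ outside $T$. Therefore
\[
e_p\sK\cong{\rm IC}(\VV)[-2p]\oplus\sK' .
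\]
Here $\sK'$ is supported on $T$, and ${\rm IC}(\VV)$ is normalized to lie in degrees $\ge0$, with $j_*\VV$ in degree $0$. It follows that
\begin{align*}
H^{2p}(\sS'(\CC),e_p\sK)&=H^0(\sS'(\CC),j_*\VV)\oplus H^{2p}(T(\CC),\sK'),\\
H^{2p}(T(\CC),e_p\sK)&=H^0(T(\CC),j_*\VV)\oplus H^{2p}(T(\CC),\sK').
\end{align*}
The class $\ch_p(\xi')$ lies in the second group, and its first component is $\sigma_p$. By Proposition~\ref{flat} it comes from the first group.

So Proposition~\ref{lift} applies to $\xi'$ and the subschemes $(\sX_n)_E$ of $\sX\times_\sS\sS'$. Push the resulting system forward along the finite \'etale maps $(\sX_n)_E\to\sX_n$ and divide by $[E:\Q]$. This gives an element of $(\varprojlim_nK_0(\sX_n))\otimes\Q$ whose Chern character on $\sX_1$ is $\ch(\xi')$. Its pullback to $(X_n)_n$ is the required $\hat\xi$.
\end{proof}

\section{Hypersurfaces through a subvariety}\label{sec.hyp}

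\noindent
In this section we construct families in which a first order lift already produces an algebraic cycle. The obstruction in absolute differential forms is that of Green and Griffiths \cite{GG}. Its computation is close to Bloch's semi-regularity map \cite{Bl} and to the infinitesimal invariants of Green and Voisin, see \cite{Gr}. The description of cycles on a generic hypersurface is in the spirit of \cite{No} and \cite{Vo}.

Let $Y$ have dimension $2w+2$ with $w\ge1$, let $L=c_1(\sO(1))$, and let $W\subset Y$ be a smooth connected subvariety of dimension $w$. Put $p=w+1$. We regard these data as defined over a countable algebraically closed field $k_0\subset\CC$.

Let $\sL=\sO(\ell)$ with $\ell\gg0$, and let $\phi_1,\dots,\phi_r$ be a $k_0$-basis of $H^0(Y,I_W\otimes\sL)$. Choose $u_1,\dots,u_r\in\CC$ algebraically independent over $k_0$. Put $k=k_0(u_1,\dots,u_r)$ and $\phi=\sum u_i\phi_i$, and let $Z\subset Y_k$ be the zero locus of $\phi$. It is smooth outside $W$ by Bertini's theorem. It is smooth along $W$ because the $d\phi_i$ generate $N_{W/Y}^\vee\otimes\sL$, whose rank exceeds $\dim W$.

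Let $\psi$ be a section of $\sL$ over $k_0$, to be chosen below. Let $C$ be a smooth $k$-algebra or $C=\CC$. The equation $\phi+t\psi=0$ defines a deformation $\tilde Z_C$ of $Z_C$ over $C[t]/(t^2)$. There is a locally split exact sequence
\begin{equation}\label{ks}
0\to\sO_{Z_C}\,dt\to\Omega^1_{\tilde Z_C/k_0}|_{Z_C}\to\Omega^1_{Z_C/k_0}\to0 .
\end{equation}
The cycle class and the boundary map of the $p$-th exterior power of \eqref{ks} give
\[
\Ob:\CH^p(Z_C)_\Q\to H^p(Z_C,\Omega^p_{Z_C/k_0})\to H^{p+1}(Z_C,\Omega^{p-1}_{Z_C/k_0}).
\]
This map is functorial in $C$. It vanishes on $\ch_p$ of any class that lifts to $K_0(\tilde Z_C)_\Q$. In particular it vanishes on cycles restricted from $Y$.

\begin{lem}\label{nonzero}
For a suitable $\psi$ we have $\Ob(W)\ne0$ over $C=k$.
\end{lem}

\begin{proof}
Put $\Theta=(\Omega^1_{Z/k_0})^\vee$, $N=N_{W/Y}$ and $N'=N_{W/Z}$. There are exact sequences
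\begin{gather*}
0\to\Theta\to T_Y|_Z\oplus\sO_Z^r\xrightarrow{(d\phi,\phi_1,\dots,\phi_r)}\sL|_Z\to0,\\
0\to N'\to N\xrightarrow{d\phi}\sL|_W\to0 .
\end{gather*}
As the $\phi_i$ vanish on $W$, the first maps to the second. We denote the maps induced by $\Theta\to N'$ by a bar. If $\epsilon\in H^1(Z,\Theta\otimes\sL^{-1})$ is the class of the first sequence, then $\bar\epsilon$ is that of the second.

The middle term of \eqref{ks} is the quotient of $\Omega^1_{Y_k/k_0}|_Z\oplus\sO_Z\,dt$ by the relation $d\phi+\psi\,dt$. So, up to sign, $\Ob$ is contraction with $\psi\epsilon$. The class $[W]\in H^p(Z,\bigwedge^p\Theta^\vee)$ is given in local equations $x_1,\dots,x_p$ of $W$ by $d\log x_1\wedge\dots\wedge d\log x_p$. Hence its Serre pairing with $\theta\in H^w(Z,\bigwedge^p\Theta\otimes\omega_Z)$ is, up to sign, the trace of $\bar\theta\in H^w(W,\omega_W)$. Put $\sM=\omega_Y\otimes\sL^w$. For $v\in H^0(Z,\Theta\otimes\sM)$ we obtain
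\begin{equation}\label{pair}
\langle\Ob(W),\epsilon^{w-1}\wedge v\rangle=\pm\,{\rm Tr}_W(\psi\,\bar\epsilon^{\,w}\wedge\bar v).
\end{equation}

We first choose $\psi$. Up to sign, multiplication by $\bar\epsilon$ is the boundary map of
\[
\textstyle0\to\bigwedge^{j+1}N'\otimes\sL^{-j}\to\bigwedge^{j+1}N\otimes\sL^{-j}\to\bigwedge^jN'\otimes\sL^{1-j}\to0 .
\]
For $\ell\gg0$ all sections of $\sL|_W$ extend to $Y$, and $h^0(W,\sL)>h^0(W,N)$. So the case $j=0$ provides $\psi$ with $\psi\bar\epsilon\neq0$. For $0<j<w$ the middle term has no $H^j$, by Serre duality and Serre vanishing. Hence $\psi\bar\epsilon^{\,w}\ne0$ in $H^w(W,\bigwedge^wN'\otimes\sL^{1-w})$. By Serre duality there is $v_0\in H^0(W,N'\otimes\sM)$ with $\psi\bar\epsilon^{\,w}\wedge v_0\ne0$.

It remains to write $v_0=\bar v$. For $\ell\gg0$ the section $v_0$ lifts to $v_1\in H^0(Y_k,T_Y\otimes\sM)$. The section $d\phi(v_1)$ of $\sL\otimes\sM|_Z$ vanishes on $W$. As $H^1(Y,\sM)=0$, it lifts to $H^0(Y_k,I_W\otimes\sL\otimes\sM)$. Serre vanishing on $Y\times Y$ shows that this space equals $\sum\phi_iH^0(Y_k,\sM)$ for $\ell\gg0$. Thus $d\phi(v_1)=\sum\phi_im_i$, and $v=(v_1,-m_1,\dots,-m_r)$ satisfies $\bar v=v_0$. Now \eqref{pair} is non-zero.
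\end{proof}

Fix such a $\psi$. Let $X\subset Y_{\CC[[t]]}$ be defined by $\phi+t\psi=0$. It is smooth over $\CC[[t]]$, with $X_1=Z_\CC$. Let $\xi_1\in K_0(X_1)_\Q$ be the class whose Chern character in the Chow ring is $W$.

\begin{prop}\label{divis}
The class $\xi_1$ satisfies condition {\rm (i)} of Theorem~\ref{main}. If some $\xi_2\in K_0(X_2)_\Q$ has the same de Rham Chern character on $X_1$ as $\xi_1$, then $[W]\in L\cdot A^{w+1}(Y)$.
\end{prop}

\begin{proof}
By the weak and hard Lefschetz theorems, $H^{2p}(Y)\to H^{2p}(X_1)$ is surjective. So $[W]$ is the restriction of a class in $F^pH^{2p}_\dR(Y_\CC/\CC)$. The pullback of this class to $X$ is horizontal, which gives (i).

Given $\xi_2$, the cycle $z=\ch_p(\xi_2|_{X_1})\in\CH^p(Z_\CC)_\Q$ has the de Rham class of $W$ and satisfies $\Ob(z)=0$. The cycle and these two properties descend to a smooth $k$-subalgebra $C\subset\CC$. Specialize at a point of $C$ with values in a finite Galois extension of $k$, and average over the Galois group. We may thus assume $z\in\CH^p(Z)_\Q$.

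The scheme $Z\setminus W$ is the generic fiber over ${\mathbb A}^r_{k_0}$ of
\[
\{(y,u)\in(Y\setminus W)\times{\mathbb A}^r:\ \textstyle\sum u_i\phi_i(y)=0\},
\]
which is a vector bundle over $Y\setminus W$. Homotopy invariance and localization give $z=\Xi|_Z+cW$ with $\Xi\in\CH^p(Y)_\Q$ and $c\in\Q$. Then $c\Ob(W)=0$, so $c=0$ by Lemma~\ref{nonzero}. Pushing forward to $Y$ gives $[W]=\ell L\cdot[\Xi]$.
\end{proof}

\begin{rmk}
The same specialization argument shows $\Ob(W_\CC)\ne0$. So $\xi_1$ itself does not lift to $K_0(X_2)_\Q$, although Theorem~\ref{main} applies if, say, $W$ is a line in $\PP^4$. This confirms the doubt expressed in \cite[Rmk.~1.3]{BEK}.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{conv}{\rm (a)}]
Suppose first that $n=2w+2$. The case $w=0$ is trivial. For $w\ge1$ the space $A^{w+2}(Y)$ is spanned by classes of smooth subvarieties, by Kleiman's smoothing theorem for $\Q$-cycles of dimension $<(n+2)/2$ \cite[Thm.~5.8]{Kl2}. So ${\bf (D)}$ and Proposition~\ref{divis} give $A^{w+2}(Y)=L\cdot A^{w+1}(Y)$.

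In general, write the graded $\Q[L]$-module $A^*(Y)$ as a sum of cyclic modules. It suffices to show that a summand living in degrees $a,\dots,b$ has $a+b\le n+1$. Indeed, a summand which meets degree $n-w$ is then generated in degree $\le w+1$.

Suppose $a+b\ge n+2$ and put $m=2b-n-2\ge b-a$. Consider $A^*(Y\times\PP^m)=A^*(Y)[h]/(h^{m+1})$ as a module over $\Q[L+h]$. By the Clebsch--Gordan rule, our summand contributes minimal generators in each of the degrees $a,\dots,b$. But $Y\times\PP^m$ has dimension $2b-2$, so by the first case there is no minimal generator in degree $b$.
\end{proof}

\section{Numerical equivalence}\label{sec.num}

\noindent
From now on we assume Theorem~\ref{conv}(a) for all varieties.

Let $Z$ be connected, smooth and projective of dimension $n$, with ample class $L$. Let $0\ne x\in H^{2n-2w}(Z)$ be a Hodge class with $Lx=0$, and put $\nu=n-2w$. By the hard Lefschetz theorem and the Hodge--Riemann relations,
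\begin{equation}\label{top}
\nu\ge0,\qquad x=L^\nu\gamma\ \text{ with $\gamma$ primitive},\qquad\langle\gamma,x\rangle\ne0 .
\end{equation}
In particular $\nu\ge1$ if $\langle x,x\rangle=0$.

\begin{lem}\label{key}
Suppose that $\nu\ge1$ and that $x^{\otimes r}$ is algebraic. Then there is $\Xi\in A^{rw+1}(Z^r)$ with
$\langle\Xi,x^{\otimes(r-1)}\otimes L^{\nu-1}\gamma\rangle\ne0$.
\end{lem}

\begin{proof}
Let $\tilde L$ be the product polarization of $Z^r$. By (a) we have $x^{\otimes r}=\tilde L^{r\nu-1}\Xi$ with $\Xi$ algebraic, and we may take $\Xi$ symmetric. Then $\langle\Xi,\tilde L^{r\nu-1}\gamma^{\otimes r}\rangle=\langle\gamma,x\rangle^r\ne0$. As $L^{\nu+1}\gamma=0$, the class $\tilde L^{r\nu-1}\gamma^{\otimes r}$ is a multiple of the symmetrization of $x^{\otimes(r-1)}\otimes L^{\nu-1}\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conv}{\rm (b)}]
Let $\sN^p\subset A^p(Y)$ be the space of numerically trivial classes. We show by induction on $w\ge-1$ that
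\begin{equation}\label{numL}
\sN^{n-w}=L^{\nu-1}\sN^{w+1}\qquad\text{for }\nu=n-2w\ge1 .
\end{equation}
For $w=-1$ both sides vanish. Let $I$ be the right side and let $J=\sN^{n-w}\cap\ker L$. By induction $\sN^{n-w}=L^\nu\sN^w+J$, and hence $I=L^\nu\sN^w+(I\cap J)$.

Suppose $I\cap J\ne J$. Then there is $0\ne x=L^\nu\gamma\in J$ with $\langle\gamma,I\cap J\rangle=0$. Also $\langle\gamma,L^\nu\sN^w\rangle=\langle x,\sN^w\rangle=0$, so $\langle\gamma,I\rangle=0$. But Lemma~\ref{key} with $r=2$ gives a class $\Xi_*x\in\sN^{w+1}$ with $\langle\gamma,L^{\nu-1}\Xi_*x\rangle\ne0$. This contradiction proves \eqref{numL}.

By \eqref{numL} for $w=p-1$, a class in $\bar A^p(Y)$ killed by $L^{n-2p+1}$ has a primitive representative in $A^p(Y)$. Positivity now follows from the Hodge--Riemann relations. It implies that $L^{n-2p}$ is injective on $\bar A^p(Y)$. Since $\bar A^{n-p}(Y)$ is dual to $\bar A^p(Y)$, this map is bijective.
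\end{proof}

Fix $(Y,L)$. Let $\sC$ be the rigid tensor category of homological motives which are summands of finite sums of objects $h(Y^m)(j)$. Betti cohomology is a faithful tensor functor $H$ from $\sC$ to graded vector spaces with the Koszul sign rule, where $\Q(1)$ has degree $-2$. The algebraic classes of $M\in\sC$ are $A(M)=\Hom(\one,M)\subset H(M)$. An \emph{ideal} is a linear subfunctor $I\subset A$. We view $\id_M$ as an element of $A(M^\vee\otimes M)$.

\begin{prop}\label{idem}
Every non-zero ideal contains $\id_Q$ for some $Q\ne0$.
\end{prop}

\begin{proof}
If $I(\one)\ne0$, take $Q=\one$. Otherwise all classes in $I$ are numerically trivial. Choose $Z=Y^m$ such that $I$ contains a non-zero class on $Z$. The space $J=I(h(Z)^\vee\otimes h(Z))$ is a two-sided ideal of the finite dimensional algebra $\End(h(Z))$. If $J$ is not nilpotent, it contains a non-zero idempotent, and we let $Q$ be the image of this idempotent.

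Suppose that $J$ is nilpotent. Among the non-zero classes of $I$ on $Z$ of highest degree there is then an $x$ with $Jx=0$. It satisfies $Lx=0$ and $\langle x,x\rangle=0$. Take $\Xi$ from Lemma~\ref{key} with $r=3$. The correspondence
\[
\varphi(y)=L^{\nu-1}\pr_{3*}\bigl(\Xi\cdot(x\otimes y\otimes1)\bigr)
\]
has degree $0$. It is the image of $x$ under a morphism of $\sC$, so it lies in $J$. But $\langle\varphi(x),\gamma\rangle\ne0$, a contradiction.
\end{proof}

\section{The supergroup of a variety}\label{sec.sup}

\noindent
The coalgebra $\sO=\int^{M\in\sC}H(M)^\vee\otimes H(M)$ of matrix coefficients is a commutative Hopf superalgebra. It represents the supergroup $G$ of tensor automorphisms of $H$, cf.\ \cite[Sec.~8]{De2}, which is a closed subgroup of ${\rm GL}(H^*(Y))\times{\mathbb G}_m$. By a representation of $G$ we mean a finite dimensional $\sO$-comodule. Representations are graded, and parity is degree modulo $2$.

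The next two lemmas are unconditional. They are a form of O'Sullivan's theory of super Tannakian hulls \cite{OS}, and we give direct proofs. In them, an \emph{image} or a \emph{kernel} is the image or kernel of $H(f)$ for a morphism $f$ of $\sC$.

\begin{lem}\label{kerim}
Every kernel is an image, and every image is a kernel.
\end{lem}

\begin{proof}
By duality it suffices to prove the first claim. Let $0\ne f:M\to M'$, with image $V\subset H(M')$. Choose $r\ge1$ such that $\Q[\Sigma_r]$ acts faithfully on $V^{\otimes r}$, while some $0\ne c\in\Q[\Sigma_{r+1}]$ kills $V^{\otimes(r+1)}$. This is possible since $r!$ grows faster than $(\dim V)^{2r}$. After multiplying by a permutation, the part $c_0\in\Q[\Sigma_r]$ of $c$ is non-zero. So $a=c_0f^{\otimes r}\ne0$.

Put $\theta=(f^{\otimes r}\otimes\id_M)\circ c$. Then $(\id\otimes f)\theta=cf^{\otimes(r+1)}=0$. If $f(v)=0$, then $\theta(y\otimes v)=a(y)\otimes v$ for all $y$. Hence the transposed morphism $(M'^{\otimes r})^\vee\otimes M^{\otimes(r+1)}\to M$ has image $\ker H(f)$.
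\end{proof}

\begin{lem}\label{hull}\mbox{}
\begin{itemize}
\item[(1)] Every subrepresentation of $H(M)$ is an image.
\item[(2)] Every representation is a quotient of some $H(M)$ and embeds into some $H(M)$.
\item[(3)] If $x\in H(M)$ is $G$-invariant, the algebraic classes $a$ for which $a\otimes x$ is algebraic form a non-zero ideal.
\end{itemize}
\end{lem}

\begin{proof}
The space $\sO$ is the colimit of the $H(M)$ over the category of pairs $(M,\lambda)$ with $\lambda\in H(M)^\vee$. This category is filtered, because $\sC$ has sums and images are kernels. So the coefficient of $(\lambda,y)$ vanishes only if $\lambda$ factors through some $H(f)$ with $f(y)=0$. Therefore the subrepresentation generated by $y$ is an intersection of kernels. It is thus a kernel, and so an image. Sums of images are images, which proves (1).

Every comodule is a subquotient of some $H(M)$, so (2) follows from (1) and duality. For (3), write the line $\Q\cdot(x,1)\subset H(M\oplus\one)$ as the image of $(g,b):N\to M\oplus\one$. Then $b\in A(N^\vee)$ is non-zero and $b\otimes x=g$ is algebraic.
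\end{proof}

We now describe $G$. Its Lie superalgebra is graded, $\fg=\bigoplus\fg^j$, and we put $\fn=\bigoplus_{j>0}\fg^j$. The elements of $\fn$ are graded derivations of $H^*(Y)$ which kill all algebraic classes on powers of $Y$. Let $G_0\subset G$ be the ordinary algebraic group of elements preserving the grading. It contains the Mumford--Tate group, so $G_0$-stable subspaces are Hodge substructures.

The group $G$ commutes with $L$ up to a scalar. So it preserves the filtration $H^{\ge j}(Y)$, which by hard Lefschetz is the Jacobson--Morozov filtration of $L$. Thus $\fg=\fg^0\oplus\fn$, and the even part of $G$ is $G_0\ltimes\exp(\fn_{\rm even})$. By the equivalence between algebraic supergroups and Harish-Chandra pairs \cite{Ma}, a representation of $G$ is a representation of $G_0$ with a $G_0$-equivariant action of $\fn$.

View $\Lambda$ as an element of $H(R)$, where $R=h(Y)^\vee\otimes h(Y)(-1)$. Its stabilizer is $G_0$. Adjoining $\Lambda$ to the morphisms of $\sC$ and splitting idempotents gives Andr\'e's category of motives built from powers of $Y$. That category is abelian semisimple \cite[Thm.~0.4]{An}, and its Tannaka group is $G_0$. Hence $G_0$ is reductive, and
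\begin{equation}\label{mot}
H(M)^{G_0}=\sum_{j\ge0}\Hom(R^{\otimes j},M)\cdot\Lambda^{\otimes j}.
\end{equation}

\begin{lem}\label{odd}
The Lie superalgebra $\fn$ is purely odd, and hence abelian.
\end{lem}

\begin{proof}
Suppose $0\ne D\in\fg^j$ with $j>0$ even. Consider the representation dual to $U(\fn)/U(\fn)^{>j}$, where $U(\fn)$ is the enveloping algebra. The augmentation is an invariant vector in it and lies in the image of $D$. By Lemma~\ref{hull}(2) and (3), the ideal $M\mapsto A(M)\cap D\,H(M)$ is therefore non-zero. By Proposition~\ref{idem} there are $Q\ne0$ and $y\in\End(H(Q))$ with $\id=Dy-yD$. Taking the ordinary trace gives a contradiction.
\end{proof}

So $U(\fn)=\bigwedge\fn$. Let $u$ be the product of a homogeneous basis of $\fn$, with $u=1$ if $\fn=0$. Then $\fn u=0$, and $G_0$ acts on $u$ through a character $\chi$.

\begin{prop}\label{alg}
If $G_0$ acts on $x\in H(M)$ through $\chi^{-1}$, then $ux$ is algebraic.
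\end{prop}

\begin{proof}
For $Q\ne0$ let $\varepsilon_Q\in H(Q^\vee\otimes Q)$ be the multiple of the parity operator on which the evaluation map takes the value $1$. It is $G_0$-invariant.

We have $\Hom_G(\bigwedge\fn,V)=V^{G_0}$, so $\bigwedge\fn$ is projective. By Lemma~\ref{hull}(2) it is a summand of some $H(N_0)$. Let $y_0\in H(N_0)$ be the image of $1$. There is a $G$-map
\[
\theta:H(N_0)\to H\bigl((N_0\otimes R)\oplus\one\bigr),\qquad y_0\mapsto(y_0\otimes\Lambda,1).
\]
By Lemma~\ref{hull}(3) and Proposition~\ref{idem}, $\id_Q\otimes\theta$ is a morphism of $\sC$ for some $Q\ne0$. Put $N=Q^\vee\otimes Q\otimes N_0$ and $y=\varepsilon_Q\otimes y_0$. We get morphisms $N\to N\otimes R$ and $N\to\one$ of $\sC$ which send $y$ to $y\otimes\Lambda$ and to $1$. Iterating the first and using \eqref{mot}, we find
\begin{equation}\label{univ}
H(M')^{G_0}=\Hom(N,M')\cdot y\qquad\text{for all }M'\in\sC .
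\end{equation}

Let $V\subset H(N)$ be the subrepresentation generated by $y$. By Lemma~\ref{hull}(1) it is the image of some $g:M'\to N$. As $G_0$ is reductive, $y$ lifts to $H(M')^{G_0}$. So by \eqref{univ} there is $f:N\to M'$ with $gf(y)=y$. Then $gf$ is an idempotent with image $V$, and $V=H(P)$ for some $P\in\sC$.

A $G$-map out of $V$ is determined by the image of $y$. By \eqref{univ} again, every $G$-invariant vector in $H(P^\vee\otimes M')$ is algebraic, for every $M'$. This applies to $u(\varepsilon_P\otimes x)\in H(P^\vee\otimes P\otimes M)$. The evaluation map sends this class to $ux$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conv}{\rm (c)}]
If $\fn=0$, then $\Lambda$ is algebraic by Proposition~\ref{alg}. Assume $\fn\ne0$. We show that $Y$ is exceptional. Let $e>0$ be the degree of $u$. It is even, since $\Q u$ is a Hodge structure of rank one.

Call a class on a power of $Y$ \emph{special} if its span is $G_0$-stable. Special classes are Hodge classes, and $L$ and $u$ preserve them. The vector $y_0$ above is $G_0$-invariant and $uy_0\ne0$. So on some $Z=Y^m$ there is a special class $z$ with $x=uz\ne0$. Fix $Z$ and choose $z$ of maximal degree. Then $Lx=u(Lz)=0$.

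Write $x=L^\nu\gamma$ as in \eqref{top}. After twisting $x$ and $\gamma$ into degree $0$, the group $G_0$ acts on both through the same character. Its square is trivial, as $\langle\gamma,x\rangle\ne0$. So $x\otimes x=u(z\otimes x)$ is $G_0$-invariant, and it is algebraic by Proposition~\ref{alg}.

Any $\fn$-invariant bilinear form $\beta$ on $H^*(Z)$ satisfies $\beta(uz,v)=\pm\beta(z,uv)$. For the Poincar\'e pairing this gives $\langle x,x\rangle=0$, so $\nu\ge1$. Now take $\Xi$ from Lemma~\ref{key} with $r=2$, and $\beta=\langle\Xi,-\otimes-\rangle$. Since $\beta(uz,L^{\nu-1}\gamma)\ne0$, we get
\[
u(L^{\nu-1}\gamma)\ne0 .
\]
The class $L^{\nu-1}\gamma$ is special, of degree $\deg z+e-2$. By maximality $e=2$.

As $e$ is the sum of the odd degrees of a basis of $\fn$, we conclude that $\fn=\fg^1$ has dimension two. Its elements have square zero by Lemma~\ref{odd}. So $U=\fn$ shows that $Y$ is exceptional.
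\end{proof}

\end{document}
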